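\documentclass{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathfrak{C}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Purification by generic priors]{A purification theorem for
  Bayesian games with generic correlated priors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove that a generic continuous or $C^1$ common prior makes best
  replies essentially unique, against all opposing strategies, in every
  Bayesian game whose payoffs are $C^2$ in own type. The same holds for
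  generic $C^\infty$ priors in a class of semialgebraic games, when
  types have at least twice the dimension of actions. It follows that
  first-price, all-pay, and multi-unit auctions generically have
  pure-strategy equilibria, with no independence or affiliation
  assumption. For the two-bidder first-price auction the conditions on
  smoothness and dimension are exact.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$ bidders compete in a first-price auction with fair
tie-breaking. Bidder $i$ observes a type $t_i\in[0,1]^d$ whose first
coordinate is her value for the object. For $r\in\{0,1,\dots,\infty\}$,
denote by $\PP^r$ the space of strictly positive joint densities of
class $C^r$, with the $C^r$ topology. A subset of this Baire space is
\emph{residual} if it contains a countable intersection of dense open
sets. For this auction our results read as follows.

\begin{corollary}\label{cor:intro}
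  If $r\le1$ or $d\ge2$, then for a residual set of priors in $\PP^r$
  the auction has an equilibrium and every equilibrium is in pure
  strategies. If $r\ge2$ and $d=1$, then for a nonempty open set of
  priors in $\PP^r$ the two-bidder auction has no pure-strategy
  equilibrium.
\end{corollary}

There are two established routes to pure-strategy equilibria in such
games. The first confines best replies to a compact set of strategies.
Athey~\cite{Ath01}, McAdams~\cite{McA03}, Reny and Zamir~\cite{RZ04}, and
Reny~\cite{Ren11} use monotone strategies, which in auctions calls for
independence or affiliation. Affiliated priors form a topologically
small set~\cite{dC07}, and with multidimensional signals affiliation no
longer guarantees a monotone equilibrium~\cite{RZ04}. The fixed point
theorem of Meneghel and Tourky~\cite{MT13} replaces order by
decomposability (see also~\cite{MT19}), but a suitable compact set must
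still be found for each game.

The second route purifies a mixed equilibrium. Mixed equilibria exist
very generally~\cite{MW85,Bal88,JS05,GW10}, and they can be purified
approximately~\cite{AKRRW83}. The exact purification theorems need a
part of each type that is independent of the other types, or otherwise
irrelevant to the opponents~\cite{Har73,RR82,MW85,BD15,HS19}. The
closest result for auctions is that of de Castro~\cite{dC12}, who obtains
pure equilibria when types split into a payoff part and a belief part
and satisfy a richness condition. We assume no such structure, and we do
not enlarge the type spaces or perturb the payoffs.

Our starting point is the conflict between compactness and
decomposability that is addressed in~\cite{MT13}. Sets of best-reply
strategies are decomposable, and Cellina and Mariconda~\cite{CM89} showed
that a norm compact decomposable set has at most one element. We show
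that generic correlation essentially puts every game in this extreme
case. The category argument follows a scheme of Mas-Colell and
Neuefeind~\cite{MN77} and Ma\~n\'e~\cite{Man96}. The work lies in finding
small smooth perturbations that serve against all opposing strategies at
once. For $r\ge2$ this draws on the packing lemma of
Haussler~\cite{Hau95} and the counting argument of K\H{o}v\'ari, S\'os,
and Tur\'an~\cite{KST54}. The obstruction in dimension one is akin to the
splitting of mass in optimal transport without a twist
condition~\cite{GM00}.

\section{The purification theorem}

There are $n\ge2$ players. The type space $T_i\subseteq\R^{d_i}$,
$d_i\ge1$, is a compact convex polytope with nonempty interior, and
$T=\prod_iT_i$. Let $\PP^r$ be the space of strictly positive probability
densities in $C^r(T)$. Lebesgue measure is denoted by $|\cdot|$.

A \emph{game} consists of standard Borel action spaces $A_i$ and Borel
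payoffs $u_i\colon T\times\prod_jA_j\to\R$ such that the functions
$t_i\mapsto u_i(t,a)$ form a bounded subset of $C^2(T_i)$. No continuity
in actions is required. A game is \emph{tame} if each $A_i$ is a
semialgebraic subset of some $\R^{k_i}$, and each $u_i$ is semialgebraic
and is a polynomial of bounded degree in $t_i$.

A \emph{strategy} $\sigma_i$ is a Markov kernel from $T_i$ to $A_i$. It
is \emph{pure} if $\sigma_i(t_i)$ is a point mass for almost every $t_i$.
When a player $i$ is fixed we write $X=T_i$, $Y=\prod_{j\ne i}T_j$, and
$t=(x,y)$. Given a prior $f$ and opposing strategies $\sigma_{-i}$, put
\[
  w_a(x,y)=\int u_i(x,y,a,a_{-i})\,\sigma_{-i}(y,da_{-i}),\qquad
  U_i(x,a)=\int_Yf(x,y)\,w_a(x,y)\,dy .
\]
The \emph{best replies} of type $x$ are the maximizers of
$U_i(x,\cdot)$. A profile is an \emph{equilibrium} if almost every type
of each player uses only best replies.

\begin{definition}\label{def:pur}
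  A prior $f$ \emph{purifies} a game if for every player $i$, every
  $\sigma_{-i}$, and almost every $x$, any two best replies $a,a'$ of
  type $x$ satisfy:
  \begin{enumerate}
  \item[(a)] $w_a(x,y)=w_{a'}(x,y)$ for almost every $y$.
  \item[(b)] $\int_Yf(x,y)\nabla_xw_a(x,y)\,dy
    =\int_Yf(x,y)\nabla_xw_{a'}(x,y)\,dy$.
  \end{enumerate}
\end{definition}

By (a), two actions tie for best only if they tie against almost every
profile of opposing types. Condition (b) is the identity that the
envelope theorem would give if types were independent.

\begin{theorem}\label{thm:main}
  For each $r\in\{0,1,\dots,\infty\}$ there is a residual set
  $\GG^r\subseteq\PP^r$ with the following properties:
  \begin{enumerate}
  \item If $r\le1$, then each $f\in\GG^r$ purifies every game.
  \item For any $r$, each $f\in\GG^r$ purifies every tame game in which
    $d_i\ge2k_i$ for all $i$.
  \end{enumerate}
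\end{theorem}

One cannot ask for $a=a'$ in all games. In matching pennies with
payoff-irrelevant types, both actions are best replies in equilibrium,
and (a) then forces almost every type to randomize (cf.~\cite{RR82}).
Best replies do become unique once a player's type affects her ranking
of actions. The next corollary places no order condition on the prior,
on the opponents' types, or on the opponents' actions.

\begin{corollary}\label{cor:lattice}
  Consider a game in which each $A_i$ is a compact sublattice of
  $\R^{k_i}$, each $u_i$ is continuous in $a$ and supermodular in $a_i$,
  and $\partial u_i/\partial t_{i1}$ is strictly increasing in $a_i$.
  Suppose that $r\le1$, or that the game is tame and $d_i\ge2k_i$ for
  all $i$. If $f\in\GG^r$, then an equilibrium exists and every
  equilibrium is pure.
\end{corollary}

For auctions of $m$ identical units, let
$V=\{v\in[0,1]^m\colon v_1\ge\dots\ge v_m\}$ and
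$T_i=V\times[0,1]^{d_i-m}$. Each bidder submits $b_i\in V$, and the $m$
highest of the $nm$ bids win. Ties are broken by a uniformly random
ranking of the bidders, and within a bidder by the index. Let $z_{ih}$ be
the indicator that $b_{ih}$ wins. The payoff of bidder $i$ is the
expectation over rankings of one of the following:
\begin{itemize}
\item \emph{Pay-as-bid}: $\sum_{h\le m}(t_{ih}-b_{ih})z_{ih}$. For $m=1$
  this is the first-price auction.
\item \emph{Uniform-price}: $\sum_{h\le m}(t_{ih}-p)z_{ih}$, where $p$ is
  the highest losing bid. Here we assume $n>m$.
\item \emph{All-pay}: $v_i(t)z_{i1}-b_{i1}$. Here $m=1$, and the
  interdependent values $v_i\colon T\to[0,1]$ are $C^2$ with
  $\partial v_i/\partial t_{i1}>0$.
\end{itemize}
Put $c_{ih}(t_i)=t_{ih}$ in the first two formats and
$c_{i1}(t_i)=\max_{t_{-i}}v_i(t)$ in the third. A bid is
\emph{admissible} if $b_i\le c_i(t_i)$ and, in the uniform-price auction,
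$b_{i1}=t_{i1}$.

\begin{corollary}\label{cor:auc}
  Suppose that $r\le1$, or that $d_i\ge2m$ for all $i$ and (in the
  all-pay auction) the $v_i$ are polynomials. If $f\in\GG^r$, then each
  of the three auctions has an equilibrium in admissible bids, and every
  such equilibrium is pure. In the pay-as-bid and all-pay auctions all
  equilibria are pure.
\end{corollary}

The last result shows that $r\le1$ cannot be relaxed in
Theorem~\ref{thm:main}(1), and that $d_i\ge2k_i$ cannot be relaxed in (2)
when $k_i=1$. We do not know whether the bound $2k_i$ is optimal for
$k_i\ge2$.

\begin{theorem}\label{thm:sharp}
  There is an open subset of $\PP^2$, containing a $C^\infty$ prior, on
  which the first-price auction with $n=2$ and $d_1=d_2=1$ has no pure
  equilibrium.
\end{theorem}

\section{Proof of Theorem~\ref{thm:main}}

Fix a player and write $d=d_i$. A \emph{menu} is a nonempty set $\WW$ of
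Borel functions $w\colon X\times Y\to\R$ such that every $w(\cdot,y)$
lies in the unit ball of $C^2(X)$. After the payoffs are scaled,
$\{w_a\colon a\in A_i\}$ is a menu for every $\sigma_{-i}$. Let $\CC_0$
be the class of all menus. For an integer $L\ge1$, let $\CC_L$ be the
class of menus whose members are polynomials of degree at most $L$ in
$x$, and which can be covered by at most $L\eta^{-d/2}$ balls of radius
$\eta$ in $L_1(X\times Y)$ for every $\eta\in(0,1]$.

\begin{lemma}\label{lem:pack}
  In a tame game with $d\ge2k_i$, each menu $\{w_a\colon a\in A_i\}$
  belongs to $\CC_L$ for some $L\ge1$.
\end{lemma}

\begin{proof}
  The packing lemma, in the form of \cite[Lemma~2.5]{FPSSZ17}, says the
  following. Suppose that a family of subsets of a finite set has at
  most $cN^k$ traces on each $N$-point subset, for all $N\ge1$, and that
  any two members differ on at least a fraction $\eta$ of the points.
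  Then the family has at most $C(c,k)\eta^{-k}$ members.

  Let $S_a=\{(x,y,a_{-i},s)\colon-1\le s<u_i(x,y,a,a_{-i})\}$, and let
  $\lambda$ be the finite atomless measure
  $dx\,dy\,\sigma_{-i}(y,da_{-i})\,ds$, where $s\in[-1,1]$. Then
  $\|w_a-w_{a'}\|_1\le\lambda(S_a\triangle S_{a'})$. The trace of $S_a$
  on $N$ given points is determined by the signs of $O(N)$ polynomials of
  bounded degree in $a\in\R^{k_i}$. By the Milnor--Thom bound there are
  $O(N^{k_i})$ such sign patterns. Apply the packing lemma to a large
  random sample from $\lambda$. It shows that any finite family of sets
  $S_a$ at mutual $\lambda$-distances at least $\eta$ has
  $O(\eta^{-k_i})$ members. A maximal such family gives the cover.
\end{proof}

Enumerate the monomials in $y$ as $\psi_1,\psi_2,\dots$. Given an integer
$R\ge1$, write $\psi=(\psi_1,\dots,\psi_R)$, and for $f\in C(T)$ put
\[
  U_f(x,w)=\int_Yfw\,dy,\qquad
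  D_f(x,w)=\Bigl(\int_Yf\,\nabla_xw\,dy,\ \int_Y\psi\,w\,dy\Bigr)
  \in\R^{d+R}.
\]
Call $w\in\WW$ \emph{$\delta$-optimal at $x$} if
$U_f(x,w)>\sup_{\WW}U_f(x,\cdot)-\delta$. Let $Z(f,\WW,\eps,\delta)$ be
the set of $x$ at which there are $\delta$-optimal $w,w'$ with
\[
  \|D_f(x,w)-D_f(x,w')\|_\infty>\eps .
\]
This set is open in $X$, because the functions $U_f(\cdot,w)$ are
equicontinuous. We say that $f$ is \emph{$(R,\eps)$-good} for a class
$\CC$ if there is $\delta>0$ such that $|Z(f,\WW,\eps,\delta)|\le\eps$
for all $\WW\in\CC$. This property becomes stronger as $R$ increases or
$\eps$ decreases.

\begin{lemma}\label{lem:baire}
  Suppose that, for all $R$ and $\eps$, every polynomial on $T$ is a
  $C^r$-limit of functions that are $(R,\eps)$-good for $\CC$. Then the
  priors that are $(R,\eps)$-good for $\CC$ for all $R$ and $\eps$ form
  a residual subset of $\PP^r$.
\end{lemma}

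\begin{proof}
  Let $f$ be $(R,\eps)$-good with constant $\delta$, and let $0<c\le2$.
  If $f'$ is uniformly close enough to $cf$, then
  $Z(f',\WW,3\eps,c\delta/2)\subseteq Z(f,\WW,\eps,\delta)$ for all
  menus, so $f'$ is $(R,3\eps)$-good. Polynomial priors are dense in
  $\PP^r$. Approximating them by good functions and normalizing, we see
  that the $(R,3\eps)$-good priors contain a dense open set. Intersect
  over $R$ and rational $\eps$.
\end{proof}

We verify the hypothesis first for $\CC_0$. The perturbation runs rapidly
through a lattice. Its amplitude is small compared with its period, but
large compared with the square of its period.

\begin{lemma}\label{lem:rough}
  Every polynomial $f$ is a $C^1$-limit of functions that are
  $(R,\eps)$-good for $\CC_0$.
\end{lemma}

\begin{proof}
  Let $\WW$ be any menu. For $p=(x,z)\in X\times[0,1]^R$ put
  \[
    F_w(p)=\int_Y\bigl(f(x,y)+z\cdot\psi(y)\bigr)w(x,y)\,dy+M_0\|p\|^2,
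    \qquad H=\sup_{w\in\WW}F_w .
  \]
  Choose $M_0$ and $M$, independently of $\WW$, so that every $F_w$ is
  convex with gradient and Hessian bounded by $M$. Then $H$ is convex
  and $M$-Lipschitz. Write $\rho_w=H-F_w\ge0$ and
  $\Delta_vH(p)=H(p+v)+H(p-v)-2H(p)\ge0$, and let $e_1,\dots,e_{d+R}$ be
  the coordinate vectors. Wherever the terms are defined,
  \begin{align}
    |(\nabla F_w(p)-\nabla F_{w'}(p))\cdot v|
      &\le\Delta_vH(p)+\rho_w(p)+\rho_{w'}(p),\label{eq:a}\\
    \rho_w(p+se_1)&\le\Delta_{2\ell e_1}H(p+se_1)+2\rho_w(p)
      \qquad(0\le s\le\ell).\label{eq:b}
  \end{align}
  For \eqref{eq:a}, add $H(p+v)\ge F_w(p)+\nabla F_w(p)\cdot v$ to
  $H(p-v)\ge F_{w'}(p)-\nabla F_{w'}(p)\cdot v$, and use symmetry. For
  \eqref{eq:b}, note that $\Delta_{se_1}\rho_w\le\Delta_{se_1}H$ gives
  $\rho_w(p+se_1)\le\Delta_{se_1}H(p)+2\rho_w(p)$. Moreover
  $\Delta_{se_1}H(p)\le\Delta_{2\ell e_1}H(p+se_1)$, because a convex
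  function $\varphi$ of one variable satisfies
  \begin{equation}\label{eq:tent}
    \Delta_h\varphi(c)=\int(h-|u-c|)^+\,\varphi''(du).
  \end{equation}

  Fix an integer $N\ge2$. Choose disjoint closed intervals
  $I_\zeta\subseteq(0,1)$ of length $(1-1/N)N^{-R}$, indexed by
  $\zeta\in\{1,\dots,N\}^R$. Choose a smooth $1$-periodic map
  $g\colon\R\to[1,N]^R$ that equals $\zeta$ on $I_\zeta$. For $\ell>0$
  so small that $(N+1)\ell^{3/2}\le1$, put
  \[
    \tau=\ell^{3/2},\qquad\delta=\ell^2,\qquad
    f_\ell(x,y)=f(x,y)+\tau\,g(x_1/\ell)\cdot\psi(y).
  \]
  Then $f_\ell\to f$ in $C^1$ as $\ell\to0$. We estimate the measure of
  $Z=Z(f_\ell,\WW,\eps,\delta)$.

  Let $X(h)$ be the set of points of $X$ at distance more than $h$ from
  the boundary. For $x\in X(2\ell)$ define
  \[
    \omega(x,\zeta)=\Delta_{2\ell e_1}H(x,\tau\zeta)
      +\sum_{j=1}^{d+R}\Delta_{\tau e_j}H(x,\tau\zeta).
  \]
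  By \eqref{eq:tent}, the integral of $\Delta_{he_j}H$ along a segment
  parallel to $e_j$ is at most $2Mh^2$. For $j>d$, the sum of
  $\Delta_{\tau e_j}H(x,\tau\zeta)$ over $\zeta_{j-d}=1,\dots,N$
  telescopes to at most $2M\tau$. Hence
  \begin{equation}\label{eq:avg}
    N^{-R}\sum_\zeta\int_{X(2\ell)}\omega(x,\zeta)\,dx
    \le C(\ell^2+\tau/N),
  \end{equation}
  with $C$ independent of $\WW$, $N$, and $\ell$.

  Let $X_\zeta$ be the set of $x\in X(3\ell)$ for which the fractional
  part of $x_1/\ell$ lies in $I_\zeta$. Take $x\in Z\cap X_\zeta$ and put
  $p=(x,\tau\zeta)$. By the definition of $Z$ there are $w,w'$ with
  $\rho_w(p),\rho_{w'}(p)<\delta$ and
  $\|\nabla F_w(p)-\nabla F_{w'}(p)\|_\infty>\eps$. For $0\le s\le\ell$,
  use \eqref{eq:b}, and then \eqref{eq:a} at $p+se_1$ with $v=\tau e_j$.
  This gives
  \[
    \eps<2M\ell+\frac{2\omega(x+se_1,\zeta)+4\delta}{\tau}.
  \]
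  So $\omega(x+se_1,\zeta)\ge\eps\tau/4$ once
  $2M\ell+4\ell^{1/2}\le\eps/2$. For any $x'$, the proportion of
  $s\in[0,\ell]$ with $x'-se_1\in X_\zeta$ is at most $N^{-R}$.
  Therefore
  \[
    \frac{\eps\tau}4\,|Z\cap X_\zeta|
    \le\frac1\ell\int_0^\ell\!\int_{X_\zeta}\omega(x+se_1,\zeta)\,dx\,ds
    \le N^{-R}\int_{X(2\ell)}\omega(x',\zeta)\,dx' .
  \]
  Sum over $\zeta$ and use \eqref{eq:avg}. Since
  $|X\setminus\bigcup_\zeta X_\zeta|\to|X|/N$ as $\ell\to0$, we obtain
  \[
    \limsup_{\ell\to0}\ \sup_{\WW}|Z|\le\frac{|X|+4C/\eps}{N},
  \]
  which is less than $\eps$ for large $N$.
\end{proof}

We turn to $\CC_L$ with $L\ge1$. Let $\Pi$ be the space of polynomial
maps $\R^d\to\R^R$ of degree at most $L$, and now let $N=2\dim\Pi+1$. Let
$\Phi$ be the space of polynomial maps $\R^d\to\R^R$ of degree at most
$L'$, where $L'\ge2N^2$ is arbitrary. Given $\phi\in\Phi$, we say that
$P,P'\in\Pi$ \emph{touch} at $x\in\R^d$ if $P(x)\ne P'(x)$ while the
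scalar function $\phi\cdot(P-P')$ and its gradient vanish at $x$. Call
$\phi$ \emph{sparse} if, for any $2N$ elements of $\Pi$, there are fewer
than $N^2$ points at which some two of them touch.

\begin{lemma}\label{lem:sparse}
  The sparse maps are dense in $\Phi$.
\end{lemma}

\begin{proof}
  Fix indices $\alpha_j,\beta_j\in\{1,\dots,2N\}$ for $j=1,\dots,N^2$.
  Consider the semialgebraic set of tuples
  $(\phi,P_1,\dots,P_{2N},x^1,\dots,x^{N^2})$ in which the points $x^j$
  are distinct and $P_{\alpha_j},P_{\beta_j}$ touch at $x^j$ for each
  $j$. The values and first derivatives of $\phi$ at $N^2$ distinct
  points can be prescribed freely, by means of affine multiples of
  $\prod_{l\ne j}\|x-x^l\|^2$. Since
  $P_{\alpha_j}(x^j)\ne P_{\beta_j}(x^j)$, the touching conditions are
  $(d+1)N^2$ independent linear equations in $\phi$. So the set has
  dimension at most
  \[
    2N\dim\Pi+dN^2+\dim\Phi-(d+1)N^2<\dim\Phi .
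  \]
  Its projection to $\Phi$ is nowhere dense. There are finitely many
  choices of indices, and every map that is not sparse lies in one of
  these projections.
\end{proof}

\begin{lemma}\label{lem:null}
  Let $\phi$ be sparse. Let $\Gamma\subseteq\Pi$ be a compact set that
  can be covered by $O(\eta^{-d/2})$ balls of radius $\eta$ as
  $\eta\to0$. Then the points at which two elements of $\Gamma$ touch
  form a null set.
\end{lemma}

\begin{proof}
  Choose $\eta$-dense sets $\Gamma_\eta\subseteq\Gamma$ with
  $O(\eta^{-d/2})$ points, and let $\nu_\eta$ give mass $\eta^{d/2}$ to
  each point. Along some sequence $\eta\to0$ these measures converge
  weakly to a finite measure $\nu$. Give $\Gamma\times\Gamma$ the maximum
  metric. A compact set $E\subseteq\Gamma\times\Gamma$ is covered by
  $\eta^{-d}(\nu_\eta\otimes\nu_\eta)(E^\eta)$ balls of radius $\eta$,
  where $E^\eta$ is its closed $\eta$-neighborhood. Thus its
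  $d$-dimensional Hausdorff measure satisfies
  \begin{equation}\label{eq:haus}
    \HH^d(E)\le C\,(\nu\otimes\nu)(E).
  \end{equation}
  In particular $\HH^d(\Gamma\times\Gamma)<\infty$, so \eqref{eq:haus}
  extends to Borel sets by inner regularity. Also $\HH^d(\Gamma)=0$, so
  the pairs with a coordinate among the countably many atoms of $\nu$
  form an $\HH^d$-null set. We may therefore delete the atoms of $\nu$
  and retain \eqref{eq:haus}.

  The set of triples $(P,P',x)$ such that $P,P'$ touch at $x$ is
  semialgebraic. By sparseness its fibers over $\Pi\times\Pi$ are finite.
  By $C^1$ cell decomposition \cite[Chapter~7]{vdD98} it is a finite
  union of graphs of $C^1$ maps on $C^1$ cells. It is thus a countable
  union of graphs of Lipschitz maps on compact sets. Let
  $\xi\colon E\to\R^d$ be the restriction of one of these maps to
  $\Gamma\times\Gamma$. It suffices to prove that $|\xi(E)|=0$.

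  Suppose not. By the Federer--Morse theorem~\cite{FM43}, a continuous
  map on a compact metric space is injective on some Borel subset with
  the same image. Let $E'\subseteq E$ be such a set for $\xi$. Since
  $\xi$ is Lipschitz, $\HH^d(E')>0$, and so $(\nu\otimes\nu)(E')>0$.
  Normalize $\nu$ and draw $P_1,\dots,P_N,P_1',\dots,P_N'$ independently
  from it. Two applications of Jensen's inequality give
  \[
    \Pr\bigl\{(P_\alpha,P'_\beta)\in E'\text{ for all }\alpha,\beta\bigr\}
    \ge\bigl((\nu\otimes\nu)(E')\bigr)^{N^2}>0 .
  \]
  The draws are almost surely distinct, and $\xi$ is injective on $E'$.
  We obtain $2N$ elements of $\Pi$ with $N^2$ distinct touching points,
  contrary to sparseness.
\end{proof}

\begin{lemma}\label{lem:smooth}
  For $L\ge1$, every polynomial on $T$ is a $C^\infty$-limit of
  polynomials that are $(R,\eps)$-good for $\CC_L$.
\end{lemma}

\begin{proof}
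  Enlarging $R$, and then $L'$, we can write the given polynomial as
  $\phi_0(x)\cdot\psi(y)$ with $\phi_0\in\Phi$. By
  Lemma~\ref{lem:sparse} it suffices to show that $f=\phi\cdot\psi$ is
  good when $\phi$ is sparse. For a member $w$ of a menu in $\CC_L$, put
  $P_w=\int_Y\psi(y)w(\cdot,y)\,dy\in\Pi$. Then
  $U_f(x,w)=\phi(x)\cdot P_w(x)$ and $D_f(x,w)=D(x,P_w)$, where
  \[
    D(x,P)=\Bigl(\sum_j\phi_j(x)\nabla P^j(x),\ P(x)\Bigr)
  \]
  and the $P^j$ are the components of $P$.

  If $f$ is not good, there are $\WW_l\in\CC_L$ such that
  $Z_l=Z(f,\WW_l,\eps,1/l)$ has measure greater than $\eps$, for
  $l=1,2,\dots$. Let $\Gamma_l$ be the closure of
  $\{P_w\colon w\in\WW_l\}$. The map $w\mapsto P_w$ is Lipschitz for the
  $L_1$ norms, and $\Pi$ is finite dimensional. So the $\Gamma_l$ are
  uniformly bounded and have covering numbers $O(\eta^{-d/2})$ uniformly
  in $l$. Along a subsequence they converge in the Hausdorff metric to a
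  set $\Gamma$ as in Lemma~\ref{lem:null}. Along this subsequence
  $|\limsup Z_l|\ge\eps$.

  The function $\pi(x)=\max_{P\in\Gamma}\phi(x)\cdot P(x)$ is Lipschitz.
  Hence we can choose $x\in\limsup Z_l$, interior to $X$, at which $\pi$
  is differentiable and no two elements of $\Gamma$ touch. Passing to
  the limit in the definition of $Z_l$ gives $P,P'\in\Gamma$ that both
  attain $\pi(x)$ and satisfy $D(x,P)\ne D(x,P')$. Both $\phi\cdot P$ and
  $\phi\cdot P'$ have gradient $\nabla\pi(x)$ at $x$. Since $P,P'$ do not
  touch, $P(x)=P'(x)$. The product rule now gives $D(x,P)=D(x,P')$, a
  contradiction.
\end{proof}

Let $\GG^r$ consist of the priors that are $(R,\eps)$-good for every
player, all $R$ and $\eps$, and all classes $\CC_L$ with $L\ge1$, and
also for $\CC_0$ if $r\le1$. It is residual by Lemmas~\ref{lem:baire},
\ref{lem:rough}, and~\ref{lem:smooth}. Take $f\in\GG^r$, a game as in the
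theorem, a player $i$, and any $\sigma_{-i}$. By Lemma~\ref{lem:pack} the
menu $\{w_a\}$ lies in one of these classes. Best replies are
$\delta$-optimal for every $\delta$. Letting $\eps\to0$, we see that for
almost every $x$ any two best replies satisfy
$D_f(x,w_a)=D_f(x,w_{a'})$ for all $R$. The first $d$ coordinates give
(b) of Definition~\ref{def:pur}. The others give (a), because a bounded
function on $Y$ is determined almost everywhere by its moments.
Theorem~\ref{thm:main} is proved.

\section{Proof of Corollaries~\ref{cor:lattice} and~\ref{cor:auc}}

We use the existence theorem of Milgrom and Weber~\cite{MW85} and
Balder~\cite{Bal88}: an equilibrium exists if the prior has a positive
density, the action spaces are compact metric, and the payoffs are
bounded, Borel, and continuous in actions.

This gives existence in Corollary~\ref{cor:lattice}. If $a,a'$ are best
replies of type $x$, then by supermodularity so are $a\wedge a'$ and
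$a\vee a'$. If these two differ, then
$\partial_{x_1}w_{a\wedge a'}<\partial_{x_1}w_{a\vee a'}$ everywhere,
which violates (b). So almost every type has a unique best reply, and
Corollary~\ref{cor:lattice} follows.

For the auctions we first need a mixed equilibrium. The next lemma is
essentially known~\cite{JS05,GW10}. We include a proof, along the lines
of~\cite{JSSZ02,JS05}, to cover our type spaces.

\begin{lemma}\label{lem:mixed}
  For every $f\in\PP^0$, each of the three auctions has an equilibrium
  in admissible bids.
\end{lemma}

\begin{proof}
  For $\theta\in V$ let $\kappa_i(t_i,\theta)=\theta\wedge c_i(t_i)$,
  with the first coordinate replaced by $t_{i1}$ in the uniform-price
  auction. This is a continuous retraction onto the admissible bids.
  Only admissible deviations need be considered. In the all-pay auction,
  $0$ is better than any inadmissible bid. In the other two,
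  $\kappa_i(t_i,\theta)$ is at least as good as $\theta$. Indeed,
  lowering bids to values raises no price and gives up only units that
  bring no gain, and under uniform pricing raising the first bid matters
  only to a bidder who was winning nothing.

  Let $V_l\subseteq V$ be finite and $1/l$-dense. The game in which
  bidder $i$ chooses $\theta\in V_l$ and bids $\kappa_i(t_i,\theta)$ has
  an equilibrium. Let $\sigma^l$ be the resulting bidding strategies, let
  $\pi_i^l(x)$ be the maximum of $U_i(x,\cdot)$ in that game, and put
  $\pi_i=\liminf_l\pi_i^l$ along the following subsequence. We choose it
  so that each measure $dt_i\,\sigma_i^l(t_i,db_i)$ converges weakly to
  some $dt_i\,\sigma_i(t_i,db_i)$, and the law of $(t,b,z)$ converges to
  the law of some $(t,b,z^*)$. Then $\sigma$ uses admissible bids. Since
  $f$ is continuous, $(t,b)$ is distributed according to $f$ and
  $\sigma$.

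  Let $o_{ih}$ be the $(m-h+1)$th highest bid of the opponents of $i$.
  Put $\underline z_{ih}=1_{\{b_{ih}>o_{ih}\}}$ and
  $\bar z_{ih}=1_{\{b_{ih}\ge o_{ih}\}}$. Both $z^*$ and the actual
  allocation $z$ lie between $\underline z$ and $\bar z$, and each has
  total $m$. For an admissible bid the payoff is
  $\sum_hg_{ih}z_{ih}$, less $b_{i1}$ in the all-pay auction. Here
  $g_{ih}$ is $(t_{ih}-b_{ih})^+$, $(t_{ih}-p)^+$, or $v_i(t)$, and is
  continuous and nonnegative. Replacing $z$ by $\underline z$, $\bar z$,
  or $z^*$ defines payoffs $\underline u_i$, $\bar u_i$, and $u_i^*$. Let
  $\underline U_i$ and $\bar U_i$ be the interim versions of the first
  two against $\sigma_{-i}$.

  Since $\underline u_i$ is lower semicontinuous,
  $\pi_i(x)\ge\underline U_i(x,b_i)$ for every admissible $b_i$. For
  almost every $x$, no $c_{ih}(x)$ is an atom of the law of $o_{ih}$. For
  such $x$, apply the last inequality to
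  $(b_i+(\eta,\dots,\eta))\wedge c_i(x)$ and let $\eta\downarrow0$. We get
  $\pi_i(x)\ge\bar U_i(x,b_i)$ for every admissible $b_i$. By Fatou's
  lemma,
  \[
    \mathbb E\,\bar u_i\le\int\pi_i\,dx\le\lim_l\int\pi_i^l\,dx
    =\mathbb E\,u_i^*\le\mathbb E\,\bar u_i .
  \]
  Hence $g_{ih}(\bar z_{ih}-z_{ih}^*)=0$ almost surely. If
  $z^*_{ih}<\bar z_{ih}$, then $b_{ih}=o_{ih}=p$. In that case $g_{ih}=0$
  forces $o_{ih}=c_{ih}(t_i)$ or, in the all-pay auction, $t_{i1}=0$.
  These are null events. So $\bar z=z^*$ has total $m$, and therefore
  $z=\bar z$, almost surely. Bidder $i$ thus earns $\int\pi_i\,dx$ under
  $\sigma$, while for almost every $x$ no bid earns more than
  $\pi_i(x)$.
\end{proof}

\begin{lemma}\label{lem:pos}
  For any $f\in\PP^0$ and any equilibrium of the pay-as-bid auction,
  every positive bid on any unit wins with positive probability.
\end{lemma}

\begin{proof}
  Almost surely no bid above its value wins, since lowering such bids to
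  the values would be a strict improvement. For $\eta>0$, all values are
  below $\eta$ with positive probability. On this event all winning
  bids, and hence all bids, are below $\eta$.
\end{proof}

Let $f$ be as in Corollary~\ref{cor:auc}. The auctions are games in our
sense, and they are tame with $k_i=m$ (for polynomial $v_i$ in the
all-pay case). So $f$ purifies them. Fix an equilibrium and a bidder $i$.
Whether her $h$th bid wins does not depend on her other bids. Let
$q_h(s,y)$ be the probability that it wins when it equals $s$ and the
opposing types are $y$. This is nondecreasing in $s$. The derivative
$\partial_{x_h}w_b(x,y)$ equals $q_h(b_h,y)$, multiplied in the all-pay
auction by $\partial v_i/\partial t_{i1}>0$. By (b), for almost every $x$
any two best replies $b,b'$ satisfy
\begin{equation}\label{eq:q}
  q_h(b_h,\cdot)=q_h(b_h',\cdot)\quad\text{almost everywhere, for each }h.
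\end{equation}
Suppose that $b_h<b_h'$ for some $h$. In the all-pay auction, $b$ is then
strictly better than $b'$. In the pay-as-bid auction, $b\wedge b'$ wins
the same units as $b'$ and is strictly cheaper by Lemma~\ref{lem:pos}.
In the uniform-price auction with admissible opposing bids, there is
positive probability that all $n-1\ge m$ opponents have first bids in
$(b_h,b_h')$. Then $b_h'$ wins and $b_h$ loses, contrary to \eqref{eq:q}.
So best replies are unique for almost every type. Together with
Lemma~\ref{lem:mixed}, this proves Corollary~\ref{cor:auc}.

\section{Proof of Theorem~\ref{thm:sharp} and Corollary~\ref{cor:intro}}

Let $x$ and $y$ be the values of bidders $1$ and $2$. For a large number
$\Lambda$ put $\eps=\Lambda^{-3}$, $I=[1-\eps,1]$, and
$s(y)=\Lambda\sin\Lambda y$. Consider the priors $f\in\PP^2$ that satisfy
the following:
\begin{enumerate}
\item[(i)] $|\partial_y\log f|<1/10$ on $[0,1]^2$.
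\item[(ii)] $|\partial_x\log f-s(y)|<1$ and $|\partial_x^2\log f|<1$ on
  $I\times[0,1]$.
\item[(iii)] $\Pr\{x\notin I\}<\eps$.
\end{enumerate}
They form an open set. It contains the smooth prior
$g(x)e^{\chi(x)s(y)}$, where $\chi$ is smooth with $|\chi|\le2\eps$ and
$\chi(x)=x-1$ on $I$, and $g>0$ is smooth, suitably normalized, and
concentrated on $I$. By (i), the ratios $f(x,y)/f(x,y')$ and the
conditional density $f(y|x)$ lie in $[9/10,10/9]$.

Suppose that such a prior has a pure equilibrium $(\beta_1,\beta_2)$. We
derive a contradiction when $\Lambda$ exceeds an absolute constant. The
first step consists of standard auction arguments.

\begin{lemma}\label{lem:shape}
  There are $\bar b>0$ and an increasing homeomorphism
  $b\colon[0,1]\to[0,\bar b]$ such that $\beta_2=b$ and
  $\beta_1\le\bar b$ almost everywhere. Each $b(t)$ is a best reply for
  type $t$ of bidder $2$ and for some type of bidder $1$.
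\end{lemma}

\begin{proof}
  By Lemma~\ref{lem:pos}, every positive type has a positive optimal
  payoff, so her best replies lie below her value. This payoff is
  continuous in the type.

  Suppose that bidder $j$ bids $c$ with positive probability, so that
  $c<1$, and let $i$ be her opponent. If $c>0$, the types of $i$ with a
  best reply in $[c/2,c]$ have payoffs, and hence profit margins, bounded
  away from zero. Moving such a bid just above $c$ raises the chance of
  winning by at least a fixed amount. So for small $\eta$ bidder $i$
  almost never bids in $(c-\eta,c]$, and $j$ gains by lowering $c$. If
  $c=0$, no positive type of $i$ has $0$ as a best reply, and so $j$
  earns nothing from $c$. Both cases are impossible. Thus the bid
  distributions are atomless and $U_1,U_2$ are continuous. It follows
  that each point in the support of a bidder's bids is a best reply for
  one of her types.

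  If one bidder almost never bids in $(c,c')$, then for the other $c$ is
  strictly better than any bid in $(c,c']$. The other's support then
  misses $(c,c']$, and by the same argument so does the first bidder's.
  Hence both supports equal an interval $[0,\bar b]$.

  For $0<c<c'\le\bar b$, type $y$ of bidder $2$ weakly prefers $c'$ to
  $c$ if and only if
  \begin{equation}\label{eq:pref}
    (y-c')\int_{\{c<\beta_1\le c'\}}f(x,y)\,dx
    \ \ge\ (c'-c)\int_{\{\beta_1\le c\}}f(x,y)\,dx ,
  \end{equation}
  with equality exactly when she is indifferent. By (i), the ratio of
  the left side to the right side has logarithmic derivative at least
  $4/5$ for $y>c'$. So $\beta_2$ is nondecreasing off a null set. Its law
  is atomless with support $[0,\bar b]$, so it agrees almost everywhere
  with an increasing homeomorphism. Continuity of $U_2$ gives the rest.
\end{proof}

Bidder $1$ in effect chooses a \emph{threshold} $t\in[0,1]$ and earns
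$(x-b(t))G(x,t)$, where $G(x,t)=\int_0^tf(y|x)\,dy$. Let
$\tau=b^{-1}\circ\beta_1$ be her equilibrium threshold, and let $\mu$ be
its law. Put $J=[0.999,1]$.

\begin{lemma}\label{lem:dens}
  There is an absolute constant $c_0>0$ such that $\mu(E)\ge c_0|E|$ for
  all Borel sets $E\subseteq J$.
\end{lemma}

\begin{proof}
  The bid $x/2$ beats all $y<x/2$ and earns type $x$ at least $x^2/5$.
  So $x-b(t)\ge x^2/5$ whenever $t$ is optimal for $x$. In particular
  $\bar b\le4/5$. Let $1/2\le t<t'\le1$ be optimal for the types $x$ and
  $x'$ respectively. Then
  \begin{align*}
    (b(t')-b(t))\,G(x',t)&\le(x'-b(t'))\,(G(x',t')-G(x',t)),\\
    (b(t')-b(t))\,G(x,t')&\ge(x-b(t))\,(G(x,t')-G(x,t)).
  \end{align*}
  The bounds on $f(y|x)$ now give
  \begin{equation}\label{eq:lip}
    \tfrac16\,b(t)^2\,(t'-t)\le b(t')-b(t)\le3(t'-t).
  \end{equation}

  Type $t$ of bidder $2$ weakly prefers $b(t)$ to $\bar b$. For
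  $t\ge0.9$, the reverse of \eqref{eq:pref} together with \eqref{eq:lip}
  gives $0.09\,\mu(t,1]\le\frac{10}3(1-t)$. Hence $\mu[0,0.99]\ge1/2$. By
  (iii), some $x\in I$ has an optimal threshold of at most $0.99$.
  Comparing it with the threshold $1$ gives
  $x-\bar b\le xG(x,0.99)\le0.991x$, so $\bar b\ge0.008$. By
  \eqref{eq:lip}, $b\ge0.005$ on $J$.

  Finally, for $t<t'$ in $J$, type $t'$ of bidder $2$ weakly prefers
  $b(t')$ to $b(t)$. So \eqref{eq:pref} gives
  $\frac{10}9\mu(t,t']\ge\frac9{20}(b(t')-b(t))$, and the lower bound in
  \eqref{eq:lip} finishes the proof.
\end{proof}

Let $I'\subseteq I$ be a Borel set of full measure in $I$ on which
$\beta_1$ is a best reply. The set $\tau(I')$ is analytic, and its
complement has $\mu$-measure less than $\eps$. By Lemma~\ref{lem:dens}
there is a compact set $E\subseteq J\cap\tau(I')$ with
$|J\setminus E|\le2\eps/c_0$. For each $t\in E$ choose $\xi(t)\in I'$
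with $\tau(\xi(t))=t$. Because the equilibrium is pure, $\xi$ is
injective.

On $I\times J$, where $x-b(t)\ge1/10$, define
\[
  \Psi(x,t)=\log(x-b(t))+\log\int_0^tf(x,y)\,dy+60(1-x)^2 .
\]
This differs from the logarithm of bidder $1$'s payoff by a function of
$x$ alone. So each $t\in E$ maximizes $\Psi(\xi(t),\cdot)$. Put
\[
  \bar s(x,t)=\frac{\int_0^t\partial_xf\,dy}{\int_0^tf\,dy},\qquad
  Q=\partial_x\Psi=\frac1{x-b(t)}+\bar s(x,t)-120(1-x).
\]
Integration by parts and (i) give
$|\int_0^ts(y)f(x,y)\,dy|\le2.1\max_yf(x,y)$. With (ii) this yields
$|\bar s|\le4$, and so $|Q|\le15$. Also $\partial_x^2f\ge-f$ by (ii), so
\[
  \partial_xQ\ge-100-1-16+120>0 .
\]
Thus each $\Psi(\cdot,t)$ is strictly convex, and so is
$\Psi^*=\max_{t\in J}\Psi(\cdot,t)$. The number $\Theta(t)=Q(\xi(t),t)$
is a subgradient of $\Psi^*$ at $\xi(t)$. Since $\xi$ is injective, so is
$\Theta\colon E\to[-15,15]$.

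Let $J_1,J_2,\dots$ be the finitely many components of
$\{t\in J\colon s(t)\ge\Lambda/2\}$. On $I\times J_k$,
\[
  \partial_t\bar s=\frac{f(x,t)}{\int_0^tf\,dy}
  \bigl(\partial_x\log f(x,t)-\bar s\bigr)
  \ge\frac9{10}\Bigl(\frac\Lambda2-5\Bigr)\ge\frac\Lambda4 .
\]
Since $b$ is increasing, $Q(x,t')-Q(x,t)\ge\frac\Lambda4(t'-t)$ for
$t<t'$ in $E\cap J_k$. So $\Psi(\cdot,t')-\Psi(\cdot,t)$ is strictly
increasing, which forces $\xi(t)\le\xi(t')$. Consequently
\[
  \Theta(t')-\Theta(t)\ge Q(\xi(t),t')-Q(\xi(t),t)\ge\frac\Lambda4(t'-t).
\]
The sets $\Theta(E\cap J_k)$ are therefore Borel and have measure at
least $\frac\Lambda4|E\cap J_k|$. They are disjoint subsets of
$[-15,15]$, so
\[
  30\ge\frac\Lambda4\Bigl(\sum_k|J_k|-\frac{2\eps}{c_0}\Bigr).
\]
As $\Lambda\to\infty$ we have $\sum_k|J_k|\to|J|/3$ and $\eps\to0$, so
this fails for large $\Lambda$. Theorem~\ref{thm:sharp} follows.

The first statement of Corollary~\ref{cor:intro} is the pay-as-bid case
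of Corollary~\ref{cor:auc} with $m=1$. For the second, the open set in
Theorem~\ref{thm:sharp} meets each $\PP^r$, $r\ge2$, in a nonempty open
set.

\end{document}
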